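\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sHom}{\mathscr{H}om}
\newcommand{\mumax}{\mu_{\max}}
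\newcommand{\mumin}{\mu_{\min}}
\newcommand{\Lmax}{L_{\max}}
\newcommand{\Lmin}{L_{\min}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}

\title[Tangent sheaves of Frobenius split varieties]{Generic nefness of tangent sheaves of Frobenius split varieties, and the Bogomolov--Sommese vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study tangent sheaves of normal projective Frobenius split varieties, in any dimension and any positive characteristic. We prove that every torsion-free quotient of a tensor power of the logarithmic tangent sheaf has pseudo-effective determinant. The proof applies the splitting to the foliation given by the Gauss map of a destabilizing subsheaf. We deduce:
(1) the Bogomolov--Sommese vanishing for Frobenius split pairs, in a strong form;
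(2) non-negativity of the second Chern class of a smooth Frobenius split variety with nef anticanonical divisor;
(3) existence of a crepant cover without differential forms, for every globally $F$-regular variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety of dimension $n\geq 1$ over an algebraically closed field $k$ of characteristic $p>0$, and let $B$ be a reduced divisor on $X$, possibly zero. The pair $(X,B)$ is \emph{$F$-split} if the Frobenius map $\sO_X\to F_*\sO_X$ has a splitting which preserves the ideal of $B$ (Mehta and Ramanathan \cite{MR85}). Such pairs are counterparts of log Calabi--Yau pairs, and \emph{globally $F$-regular} varieties are counterparts of varieties of Fano type (see \cite{SS}). A splitting gives vanishing theorems for line bundles at once, but it does not visibly restrict the subsheaves of the cotangent sheaf. Our main theorem, Theorem~\ref{thm:main}, says that none of these subsheaves has positive degree for any polarization. We describe its consequences under three headings.

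\subsection{The Bogomolov--Sommese vanishing}

We write $\Omega^{[i]}_X(\log B)$ for the sheaf of reflexive logarithmic $i$-forms, and $\kappa(D)$ for the Iitaka dimension of a Weil divisor $D$.

\begin{thm}[see Corollary~\ref{cor:BS}]\label{thm:intro-BS}
Let $(X,B)$ be $F$-split. Then
\[
H^0\bigl(X,(\Omega^{[i]}_X(\log B)\otimes\sO_X(-D))^{\vee\vee}\bigr)=0
\]
for every $i\geq 0$ and every Weil divisor $D$ with $\kappa(D)>0$.
\end{thm}

In characteristic zero, the theorem of Bogomolov and Sommese gives this vanishing for simple normal crossing pairs when $\kappa(D)>i$ (see \cite[Corollary~6.9]{EV}). Greb, Kebekus, Kov\'acs and Peternell \cite{GKKP} and Graf \cite{Graf} extended it to log canonical pairs. In positive characteristic it is false, even for Fano varieties with mild singularities: this failure underlies Koll\'ar's non-rationality theorem \cite{Kollar}. The problem is then whether a splitting hypothesis restores it. Kawakami \cite{Kaw21} studied this problem for smooth globally $F$-regular threefolds. Using the minimal model program, he proved the case $i=1$, $B=0$ for $p>3$. He also treated surface pairs in large characteristic \cite{Kaw22}. To our knowledge, the general case was open. Theorem~\ref{thm:intro-BS} settles it for all $n$, $i$ and $p$, and replaces the condition $\kappa(D)>i$ by $\kappa(D)>0$.

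\subsection{Generic nefness and the second Chern class}

\begin{thm}[= Theorem~\ref{thm:main}(c) and Corollary~\ref{cor:c2}]\label{thm:intro-nef}
Let $(X,B)$ be $F$-split. Then every torsion-free quotient of $T_X(-\log B)^{\otimes m}$, $m\geq 1$, has pseudo-effective determinant. If moreover $X$ is smooth, $n\geq 2$ and $-K_X$ is nef, then $c_2(X)\cdot H_1\cdots H_{n-2}\geq 0$ for all ample divisors $H_1,\dots,H_{n-2}$.
\end{thm}

In characteristic zero, Ou \cite{Ou} proved the generic nefness of the tangent sheaf, and the inequality for $c_2$, for manifolds with nef anticanonical divisor. His proof relies on the algebraicity theorem for foliations of Campana and P\u{a}un \cite{CP}. In positive characteristic, the tangent bundle of a smooth $F$-split variety with $K_X\sim 0$ is known to be strongly semistable, by work of Langer \cite{Langer15} and of Patakfalvi and Zdanowicz \cite{PZ}; that argument goes through non-uniruledness. The first assertion of Theorem~\ref{thm:intro-nef} has no hypothesis on $K_X$. It fails for smooth Fano varieties without the splitting (Example~\ref{ex:nonsplit}).

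The method of turning a step of a Harder--Narasimhan filtration into a $p$-closed foliation is due to Miyaoka \cite{Miy-fol}; see also Shepherd-Barron \cite{SB}. The obstacle to using it for a fixed $p$ is that Frobenius pull-backs and tensor products may destroy semistability. Mehta and Ramanathan \cite[Theorem~2.1]{MR83} showed that this does not happen when $\mumax(\Omega^1_X)\leq 0$, but that is the inequality we want. We therefore argue in the opposite order. A subsheaf which destabilizes a Frobenius pull-back has a Gauss map, and the kernel of its differential is a foliation whose normal sheaf has negative degree (cf.\ \cite{Langer15}, where foliations are likewise used to study Frobenius instability). A splitting excludes such a foliation.

\subsection{Crepant covers of globally $F$-regular varieties}

A globally $F$-regular variety can carry nonzero reflexive forms (Example~\ref{ex:toric}). They are all accounted for by one inseparable cover:

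\begin{thm}[see Theorem~\ref{thm:cover}]
Let $X$ be globally $F$-regular. Then there is a finite purely inseparable morphism $\pi:Y\to X$ from a globally $F$-regular variety such that $K_Y\sim\pi^*K_X$, and such that $((\Omega^1_Y)^{\otimes m})^{\vee\vee}$ has no pseudo-effective subsheaf of rank one for any $m\geq 1$.
\end{thm}

In \S\ref{sec:slopes} we set up slopes with respect to an arbitrary degree function, and compute the differential of the Gauss map of a subsheaf. In \S\ref{sec:main} we bound the normal sheaf of a foliation and prove the main theorem. The applications are given in \S\ref{sec:appl}.

\section{Slopes and Gauss maps of subsheaves}\label{sec:slopes}

No splitting is assumed in this section. We denote by $K$ the function field of $X$, and by $F$ the absolute Frobenius morphism. An open subset of $X$ is \emph{big} if its complement has codimension at least two. We identify coherent sheaves which agree on a big open subset. Thus tensor operations and Frobenius pull-backs of torsion-free sheaves are formed on a big open subset where $X$ is smooth and the sheaves are locally free. Global sections are those of the reflexive extension.

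\begin{defn}
A \emph{degree function} on $X$ is a homomorphism $\deg:\Cl(X)\to\ZZ$ which is non-negative on effective divisors. For a torsion-free sheaf $E\neq 0$, we set $\deg E:=\deg c_1(E)$ and $\mu(E):=\deg E/\rk E$.
\end{defn}

The basic example is $D\mapsto D\cdot H_1\cdots H_{n-1}$ with ample $H_i$. For any degree function, the degrees of the subsheaves of $E$ are integers bounded from above, since $E\subset\sO_X(H)^{\oplus N}$ for some ample $H$. Hence $E$ has a Harder--Narasimhan filtration. We write $\mumax(E)$ and $\mumin(E)$ for its extreme slopes. As usual, $\mumin(E)=-\mumax(E^\vee)$, and $\Hom(E,E')=0$ if $\mumin(E)>\mumax(E')$. Following Langer \cite{Langer04}, we set
\[
\Lmax(E):=\lim_{e\to\infty}p^{-e}\mumax(F^{e*}E),\qquad
\Lmin(E):=-\Lmax(E^\vee).
\]
The sequence is non-decreasing and bounded by $\deg H$, so the limit exists. Both invariants are multiplied by $p$ under $F^*$, and $\Lmin(E)\leq\mu(E)\leq\Lmax(E)$.

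\begin{rem}\label{rem:psef}
Let $N(X)$ be the quotient of $\Cl(X)$ by the classes $D$ such that $D\cdot H_1\cdots H_{n-1}=0$ for all ample $H_i$. It is free of finite rank. We call $D$ \emph{pseudo-effective} if its class lies in the closed cone in $N(X)_{\mathbb R}$ spanned by effective divisors. For $\QQ$-factorial $X$ this is the usual notion.

The dual cone contains the functionals $H_1\cdots H_{n-1}$, which span the dual space. It therefore has non-empty interior, and its rational points are dense in it. Consequently, if $\deg D\geq 0$ for every degree function, then $D$ is pseudo-effective.
\end{rem}

\subsection{Asymptotic slopes}

We fix a degree function. The next lemma is due to Ramanan and Ramanathan \cite{RR} for ample polarizations. We include their argument, because we need it for all degree functions.

\begin{lem}\label{lem:tensor}
$\Lmax(E_1\otimes E_2)\leq\Lmax(E_1)+\Lmax(E_2)$.
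\end{lem}

\begin{proof}
It suffices to show $\mu(S)\leq\Lmax(E_1)+\Lmax(E_2)$ for a subsheaf $S\subset E_1\otimes E_2$ of rank $j>0$, since this can then be applied to the Frobenius pull-backs. Antisymmetrization embeds $\det S$ in $E_1^{\otimes j}\otimes E_2^{\otimes j}$. Let $V_i$ be the generic fiber of $E_i$, and let $v\in W:=V_1^{\otimes j}\otimes V_2^{\otimes j}$ span the generic fiber of $\det S$.

\emph{Step 1.}
For a one-parameter subgroup $\lambda$ of $\GL(V_1)\times\GL(V_2)$, let $\|\lambda\|^2$ be the sum of the squares of its weights on $V_1\oplus V_2$. Let $m(\lambda)$ be the least weight occurring in $v$; it is positive for a suitable central $\lambda$. By Kempf's theorem \cite[Theorems~3.4 and~4.2]{Kempf}, the maximum of $m(\lambda)/\|\lambda\|$ over $\overline K$ is attained by some $\lambda$ defined over the perfect closure of $K$. A Frobenius pull-back multiplies both sides of the desired inequality by $p$, so we may assume that $\lambda$ is defined over $K$.

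Let $V_i=\bigoplus_aV_{i,a}$ and $W=\bigoplus_aW_a$ be the weight decompositions. Set $m:=m(\lambda)$, and let $v_m\in W_m$ be the component of $v$. We have $V_{i,a}=0$ for $a<0$. Otherwise, replacing the negative weights by zero would decrease $\|\lambda\|$ without decreasing $m(\lambda)$.

By \cite[Proposition~1.12]{RR}, the optimality of $\lambda$ implies the following. There are integers $N,c>0$ and a homogeneous polynomial $f$ of degree $N$ on $W_m$ such that $f(v_m)\neq 0$ and
\begin{equation}\label{eq:semiinv}
f(gw)=\prod_{i,a}\det(g_{i,a})^{ca}\cdot f(w)
\qquad\text{for } g=(g_{i,a})\in\prod_{i,a}\GL(V_{i,a}).
\end{equation}
In bases of the $V_{i,a}$, the space of polynomials satisfying \eqref{eq:semiinv} is defined over $k$. So we may take $f$ with coefficients in $k$. Letting $g$ be a scalar on one $V_i$ and the identity on the other, we get
\begin{equation}\label{eq:weights}
Nj=c\sum_a a\dim V_{i,a}\qquad(i=1,2).
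\end{equation}

\emph{Step 2.}
Let $E_i^{a}\subset E_i$ be the saturated subsheaf with generic fiber $\bigoplus_{b\geq a}V_{i,b}$, and set $G_{i,a}:=E_i^a/E_i^{a+1}$. These filtrations induce a filtration of $E_1^{\otimes j}\otimes E_2^{\otimes j}$ by subbundles on a big open subset, whose $m$-th step contains $\det S$. We project $\det S$ to the $m$-th graded piece, which is a direct sum of tensor products of the $G_{i,a}$, and apply $f$. By \eqref{eq:semiinv}, this defines a homomorphism
\[
(\det S)^{\otimes N}\longrightarrow\bigotimes_{i,a}(\det G_{i,a})^{\otimes ca},
\]
which is nonzero because $f(v_m)\neq0$. Therefore
\[
N\deg S\leq c\sum_{i,a}a\deg G_{i,a}
=c\sum_i\sum_{a\geq1}\deg E_i^a
\leq c\sum_i\Lmax(E_i)\sum_{a\geq 1}\rk E_i^a .
\]
By \eqref{eq:weights}, the right hand side equals $Nj(\Lmax(E_1)+\Lmax(E_2))$.
\end{proof}

The following is a weak form of \cite[Theorem~2.7]{Langer04}, which suffices for us.

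\begin{lem}\label{lem:gap}
Assume that $\Lmax(E)>\mu(E)$. Then there are $e\geq0$ and a saturated subsheaf $0\neq S\subsetneq F^{e*}E$ such that $\Lmin(S)>\Lmax(F^{e*}E/S)$.
\end{lem}

\begin{proof}
Set $r:=\rk E$ and $\ell:=\Lmax(E)$. For $0\leq s\leq r$, let $P(s)$ be the supremum of $p^{-e}\deg S$ over all $e$ and all subsheaves $S\subset F^{e*}E$ of rank $s$. Then $\ell=\max_{s>0}P(s)/s$. Let $s>0$ be the largest integer with $P(s)=s\ell$. Since $P(r)=\deg E<r\ell$, we have $s<r$. We take $\delta>0$ such that
\[
P(s+j)\leq(s+j)\ell-j\delta\qquad(1\leq j\leq r-s).
\]
Let $0<\epsilon<\delta/2$. We choose a saturated $S\subset F^{e*}E$ of rank $s$ with $p^{-e}\deg S>s\ell-\epsilon$, and set $Q:=F^{e*}E/S$.

If $M$ is a torsion-free quotient of $F^{e'*}S$ of rank $j>0$, then
\[
p^{-e-e'}\deg M>s\ell-\epsilon-P(s-j)\geq j\ell-\epsilon .
\]
If $M$ is a subsheaf of $F^{e'*}Q$ of rank $j>0$, then
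\[
p^{-e-e'}\deg M<P(s+j)-s\ell+\epsilon\leq j(\ell-\delta)+\epsilon .
\]
Hence $p^{-e}\Lmin(S)\geq\ell-\epsilon>\ell-\delta+\epsilon\geq p^{-e}\Lmax(Q)$.
\end{proof}

\subsection{Gauss maps of subsheaves of Frobenius pull-backs}

\begin{defn}
A \emph{foliation} on $X$ is a saturated subsheaf $\sG\subset T_X$ which is closed under Lie brackets and $p$-th powers. We allow $\sG=0$ and $\sG=T_X$. A prime divisor is \emph{$\sG$-invariant} if $\sG$ preserves its ideal at its generic point.
\end{defn}

Let $E$ be torsion-free. Let $0\neq S\subsetneq F^*E$ be a saturated subsheaf of rank $s$, with quotient $Q$. The sheaf $F^*E$ has the canonical connection $\nabla$, given by $\nabla_\partial(f\otimes u)=\partial(f)\otimes u$. Its second fundamental form along $S$ is the $\sO_X$-linear map
\[
\theta_S:T_X\longrightarrow\sHom(S,Q),\qquad \theta_S(\partial)(u)=\nabla_\partial u \bmod S .
\]

To compute it, we take a basis of the generic fiber of $E$. This gives a horizontal basis of the generic fiber of $F^*E$. After reordering the basis, the generic fiber of $S$ is spanned by the rows of a matrix
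\[
\begin{bmatrix} I_s & A\end{bmatrix},\qquad A=(a_{ij}),\quad a_{ij}\in K.
\]
The $a_{ij}$ are the coordinates of a rational map from $X$ to a Grassmann variety, the \emph{Gauss map} of $S$ in this basis. The operator $\nabla_\partial$ sends these rows to the rows of $\begin{bmatrix}0&\partial A\end{bmatrix}$. Thus $\theta_S(\partial)$ has the matrix $\partial A$, and $\theta_S$ is the differential of the Gauss map.

\begin{lem}\label{lem:gauss}
The kernel of $\theta_S$ is a foliation. If $\theta_S=0$, then $S=F^*S'$ for a saturated subsheaf $S'\subset E$.
\end{lem}

\begin{proof}
The kernel is saturated, since $\sHom(S,Q)$ is torsion-free. Its generic fiber consists of the derivations of $K$ which kill all the $a_{ij}$, and this condition is preserved by brackets and $p$-th powers.

The second assertion is Cartier descent. If $\theta_S=0$, then $a_{ij}=b_{ij}^p$ with $b_{ij}\in K$. Let $S'\subset E$ be the saturated subsheaf spanned generically by the rows of $\begin{bmatrix}I_s&(b_{ij})\end{bmatrix}$. Then $F^*S'$ and $S$ are subbundles on a big open subset with the same generic fiber, so they coincide.
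\end{proof}

\section{Generic nefness of logarithmic tangent sheaves}\label{sec:main}

In this section $(X,B)$ is $F$-split. Explicitly, we are given an additive map $\phi:\sO_X\to\sO_X$ such that
\begin{equation}\label{eq:split}
\phi(f^pg)=f\phi(g),\qquad\phi(1)=1,\qquad\phi(\sO_X(-B))\subset\sO_X(-B).
\end{equation}
We denote by $T_X(-\log B)\subset T_X$ the sheaf of derivations preserving $\sO_X(-B)$. It is closed under brackets and $p$-th powers, and its dual is $\Omega_X^{[1]}(\log B)$.

\begin{thm}[Main theorem]\label{thm:main}
Let $(X,B)$ be $F$-split, and fix any degree function on $X$. Then:
\begin{enumerate}
\item The Frobenius pull-backs of a semistable sheaf are semistable.
\item $\mumin(T_X(-\log B)^{\otimes m})\geq0$ for all $m\geq1$.
\item For all $m\geq 1$, the divisor $c_1(Q)$ is pseudo-effective for every torsion-free quotient $Q$ of $T_X(-\log B)^{\otimes m}$, and $-c_1(M)$ is pseudo-effective for every subsheaf $M$ of $\Omega_X^{[1]}(\log B)^{\otimes m}$.
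\end{enumerate}
\end{thm}

The splitting enters only through Proposition~\ref{prop:normal} in \S\ref{sec:fol}. We apply that proposition twice: to Gauss maps in \S\ref{sec:descent}, which gives (a), and to the tangent sheaf in \S\ref{sec:tangent}, which gives (b) and (c).

\begin{rem}
The theorem applies to $(X,\lfloor\Delta\rfloor)$ whenever $(X,\Delta)$ is globally sharply $F$-split in the sense of \cite{SS}. Indeed, with $B=\lfloor\Delta\rfloor$, the map $\sO_X\to F^e_*\sO_X((p^e-1)B)$ then has a splitting $\psi$ for some $e>0$, and $\phi(g):=\psi(g^{p^{e-1}})$ satisfies \eqref{eq:split}.
\end{rem}

\begin{ex}\label{ex:nonsplit}
Let $r\geq p$, and consider the well-known smooth hypersurface
\[
X=\Bigl(\sum_{i=0}^r x_iy_i^p=0\Bigr)\subset\PP^r\times\PP^r .
\]
It is a Fano variety, since $\omega_X^{-1}=\sO_X(r,r+1-p)$. The differential of the equation involves no $dy_i$, so
\[
\Omega^1_X\simeq\bigl(\mathrm{pr}_1^*\Omega^1_{\PP^r}/\sO_X(-1,-p)\bigr)\oplus\mathrm{pr}_2^*\Omega^1_{\PP^r}.
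\]
Hence $T_X$ has a quotient with determinant $\sO_X(r,-p)$. This is negative on the curves contracted by $\mathrm{pr}_1$, which cover $X$, so it is not pseudo-effective. Thus ampleness of $-K_X$ cannot replace the splitting in (c).
\end{ex}

\subsection{Normal sheaves of foliations}\label{sec:fol}

Let $\sG$ be a foliation of rank $g$, and let $U\subset X$ be a smooth big open subset on which $\sG$ is a subbundle. Let $\sA\subset\sO_U$ be the sheaf of functions killed by $\sG$. The inclusions $\sO_U^p\subset\sA\subset\sO_U$ define morphisms
\[
U\xrightarrow{\ \rho\ }Z:=(U,\sA)\longrightarrow U':=(U,\sO_U^p).
\]
By \cite[Proposition~2.4 and Corollary~3.4]{Ekedahl}, the variety $Z$ is smooth, $\rho$ is finite and flat of degree $p^g$, and $\omega_U\simeq\rho^*\omega_Z\otimes(\det\sG)^{\otimes(p-1)}$. The pull-back of $\omega_{U'}$ to $U$ is $\omega_U^{\otimes p}$. Hence
\begin{equation}\label{eq:canonical}
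\rho^*\omega_{Z/U'}\simeq(\omega_U\otimes\det\sG)^{\otimes(1-p)}\simeq\det(T_U/\sG)^{\otimes(p-1)}.
\end{equation}

\begin{prop}\label{prop:normal}
Let $B_\sG$ be the sum of the $\sG$-invariant components of $B$. Then
\[
(p-1)\bigl(c_1(T_X/\sG)-B_\sG\bigr)
\]
is linearly equivalent to an effective divisor.
\end{prop}

\begin{proof}
By duality for finite morphisms, $\omega_{Z/U'}=\sHom_{\sO_U^p}(\sA,\sO_U^p)$. This sheaf has the global section
\begin{equation}\label{eq:sigma}
\sigma:\sA\to\sO_U^p,\qquad\sigma(a):=\phi(a)^p,
\end{equation}
which is nonzero because $\sigma(1)=1$. By \eqref{eq:canonical}, it remains to show that $\rho^*\sigma$ vanishes to order at least $p-1$ along each component $C$ of $B_\sG$.

Let $O$ and $A$ be the stalks of $\sO_U$ and $\sA$ at the generic point of $C$. They are discrete valuation rings, and $O$ is free of rank $p^g$ over $A$. Since $\sG$ is a subbundle tangent to $C$, it induces $g$ linearly independent derivations of $k(C)$. These kill the residue field of $A$. The residue degree of $O$ over $A$ is therefore at least $p^g$, so the ramification index is one. In other words, some $b\in A$ is a uniformizer of $O$.

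By \eqref{eq:split} we have $\phi(bO)\subset bO$, so $\sigma(bA)\subset b^pO^p$. Thus $\sigma'(a):=\sigma(ba)/b^p$ defines an element of $\Hom_{O^p}(A,O^p)$. It satisfies $\sigma'(b^{p-1}a)=\sigma(a)$, which means that $\sigma=b^{p-1}\sigma'$.
\end{proof}

\begin{ex}
For the foliation of $\PP^2$ by the lines through a point, the normal sheaf has degree $2$. In this case Proposition~\ref{prop:normal} says that three concurrent lines are never compatibly split.
\end{ex}

\subsection{Descent of destabilizing subsheaves}\label{sec:descent}

\begin{prop}\label{prop:descent}
Let $0\neq S\subsetneq F^*E$ be a saturated subsheaf with quotient $Q$, and assume that $\Lmin(S)>\Lmax(Q)$. Then $S=F^*S'$ for a saturated subsheaf $S'\subset E$, and $\Lmin(S')>\Lmax(E/S')$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:gauss}, $\sK:=\ker\theta_S$ is a foliation. Hence $\deg(T_X/\sK)\geq0$ by Proposition~\ref{prop:normal}. On the other hand, $\theta_S$ embeds $T_X/\sK$ in $S^\vee\otimes Q$, and Lemma~\ref{lem:tensor} gives
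\[
\mumax(S^\vee\otimes Q)\leq\Lmax(Q)-\Lmin(S)<0 .
\]
It follows that $T_X/\sK=0$. Thus $\theta_S=0$, and $S=F^*S'$ by Lemma~\ref{lem:gauss}. The last inequality is obtained by dividing the hypothesis by $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Suppose that some $F^{e*}E$ is not semistable. Then $\Lmax(E)>\mu(E)$. We take the subsheaf given by Lemma~\ref{lem:gap} and apply Proposition~\ref{prop:descent} repeatedly. This yields a saturated subsheaf $0\neq S_0\subsetneq E$ with
\[
\mu(S_0)\geq\Lmin(S_0)>\Lmax(E/S_0)\geq\mu(E/S_0).
\]
Hence $E$ is not semistable.
\end{proof}

\begin{cor}\label{cor:tensor}
For nonzero torsion-free sheaves on $X$, we have
\[
\mumin(F^*E)=p\,\mumin(E),\qquad \mumin(E_1\otimes E_2)\geq\mumin(E_1)+\mumin(E_2).
\]
\end{cor}

\begin{proof}
By (a), $F^*$ preserves Harder--Narasimhan filtrations. This gives the equality, and shows that $\Lmin=\mumin$. The inequality is then the dual of Lemma~\ref{lem:tensor}.
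\end{proof}

\subsection{The Harder--Narasimhan filtration of the tangent sheaf}\label{sec:tangent}

We write $T:=T_X(-\log B)$.

\begin{lem}\label{lem:HNfol}
Let $\sH\subsetneq T$ be a saturated subsheaf. Assume that either $\sH=0$, or
\[
\mumin(\sH)\geq0\quad\text{and}\quad\mumin(\sH)>\mumax(T/\sH).
\]
Then the saturation $\sG$ of $\sH$ in $T_X$ is a foliation, and $c_1(T/\sH)=c_1(T_X/\sG)-B_\sG$.
\end{lem}

\begin{proof}
For the first assertion we may assume $\sH\neq0$. The bracket induces an $\sO_X$-linear map $\sH\otimes\sH\to T/\sH$. It is zero, because Corollary~\ref{cor:tensor} gives
\[
\mumin(\sH\otimes\sH)\geq2\mumin(\sH)>\mumax(T/\sH).
\]
Thus $\sH$ is closed under brackets. By the formulas of Jacobson and Hochschild, $\partial\mapsto\partial^p$ then induces an $\sO_X$-linear map $F^*\sH\to T/\sH$. This is also zero, because $\mumin(F^*\sH)=p\,\mumin(\sH)>\mumax(T/\sH)$. Hence $\sG$ is a foliation.

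Since $\sH=\sG\cap T$, we have an injection $T/\sH\to T_X/\sG$ with cokernel $T_X/(T+\sG)$. This cokernel is supported on $B$. At the generic point of a component $C$ of $B$, the sheaf $T_X/T$ has length one. So the cokernel has length one there if $\sG\subset T$, that is, if $C$ is $\sG$-invariant, and length zero otherwise. The formula for $c_1$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
Suppose that $\mumin(T)<0$. Let $\sH\subsetneq T$ be the step of the Harder--Narasimhan filtration formed by the factors of non-negative slope; we take $\sH=0$ if there is no such factor. Then $\mumax(T/\sH)<0$, and in particular $\deg(T/\sH)<0$. But Lemma~\ref{lem:HNfol} and Proposition~\ref{prop:normal} show that $(p-1)c_1(T/\sH)$ is linearly equivalent to an effective divisor, a contradiction.

Hence $\mumin(T)\geq0$, and (b) follows from Corollary~\ref{cor:tensor}. For $Q$ and $M$ as in (c), we now have $\deg Q\geq0$ and $\deg M\leq0$ for every degree function. Thus (c) follows from Remark~\ref{rem:psef}.
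\end{proof}

\section{Differential forms, Chern classes, and crepant covers}\label{sec:appl}

We fix an ample Cartier divisor $H$ on $X$. Unless otherwise stated, the degree function is $\deg D=D\cdot H^{n-1}$. It is positive on nonzero effective divisors.

\subsection{Differential forms}

\begin{cor}\label{cor:BS}
Let $(X,B)$ be $F$-split, and let $E$ be $\Omega^{[i]}_X(\log B)$ or the reflexive hull of $\Omega_X^{[1]}(\log B)^{\otimes i}$, where $i\geq0$.
\begin{enumerate}
\item If there is a nonzero map $\sO_X(D)\to E$, then $-D$ is pseudo-effective. Moreover, either $\kappa(D)=-\infty$ or $D$ is torsion in $\Cl(X)$.
\item $h^0(X,E)\leq\rk E$. In particular, $h^0(X,\Omega_X^{[i]}(\log B))\leq\binom ni$.
\end{enumerate}
\end{cor}

\begin{proof}
The case $i=0$ is clear. For $i>0$, antisymmetrization embeds the $i$-th exterior power in the $i$-th tensor power. So Theorem~\ref{thm:main}(c) applies to every subsheaf of $E$.

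(a) We obtain that $-D$ is pseudo-effective, and hence $\deg D\leq0$. If $mD$ is linearly equivalent to an effective divisor for some $m>0$, then that divisor is zero.

(b) Let $M\subset E$ be the reflexive hull of the subsheaf generated by $H^0(X,E)$, and let $r:=\rk M$. Choose $r$ generically independent sections. The determinant of the resulting map $\sO_X^{\oplus r}\to M$ vanishes on an effective divisor of degree $\deg M\leq0$, hence on no divisor. Thus $M\simeq\sO_X^{\oplus r}$ and $h^0(X,E)=r$.
\end{proof}

Part (a) proves Theorem~\ref{thm:intro-BS}.

\begin{rem}
Both parts are sharp. Ordinary abelian varieties, and projective toric varieties with their toric boundaries, are $F$-split and have trivial $\Omega^{[1]}_X(\log B)$.
\end{rem}

\begin{rem}
The vanishing passes to birational models, which need not be $F$-split. Let $f:X'\to X$ be a birational morphism from a normal projective variety, and let $B'$ be a reduced divisor with $f_*B'\leq B$. A nonzero map $\sO_{X'}(D')\to\Omega^{[i]}_{X'}(\log B')$ induces a nonzero map $\sO_X(f_*D')\to\Omega_X^{[i]}(\log B)$. Hence $\kappa(D')\leq\kappa(f_*D')\leq0$.
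\end{rem}

\subsection{The second Chern class}

With Theorem~\ref{thm:main} at hand, Miyaoka's argument \cite[\S6]{Miy-chern} applies, as it does in \cite{Ou}.

\begin{cor}\label{cor:c2}
Let $X$ be smooth and $F$-split, with $n\geq2$ and $-K_X$ nef. Then $c_2(X)\cdot H_1\cdots H_{n-2}\geq0$ for all ample divisors $H_1,\dots,H_{n-2}$.
\end{cor}

\begin{proof}
We omit the factor $H_1\cdots H_{n-2}$ from all intersection numbers. Set $c_1:=-K_X$ and $A:=c_1+\epsilon H$ with rational $\epsilon>0$. As the degree function we use a positive integral multiple of $D\mapsto D\cdot A$. Let $G_i$ be the Harder--Narasimhan factors of $T_X$, of rank $r_i$, and set $d_i:=c_1(G_i)\cdot A$. By Theorem~\ref{thm:main}, we have $d_i\geq0$, and all Frobenius pull-backs of $G_i$ are semistable.

For such sheaves Bogomolov's inequality $2r_ic_2(G_i)\geq(r_i-1)c_1(G_i)^2$ holds \cite[Theorem~3.2]{Langer04}. The Hodge index theorem gives $c_1(G_i)^2\leq d_i^2/A^2$. Since $\sum d_i^2\leq(\sum d_i)^2$, we get
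\[
2c_2(X)=c_1^2+\sum_i\bigl(2c_2(G_i)-c_1(G_i)^2\bigr)
\geq c_1^2-\sum_i\frac{d_i^2}{r_iA^2}
\geq c_1^2-\frac{(c_1\cdot A)^2}{A^2}.
\]
Set $a:=c_1^2\geq0$, $b:=c_1\cdot H\geq0$ and $h:=H^2>0$. The right hand side equals
\[
\frac{\epsilon^2(ah-b^2)}{a+2\epsilon b+\epsilon^2h}.
\]
This is non-negative if $b=0$, and tends to zero with $\epsilon$ if $b>0$.
\end{proof}

\subsection{Crepant covers}

Let $R(X,H):=\bigoplus_{m\geq0}H^0(X,\sO_X(mH))$, and let $s(X,H)\in[0,1]$ be the $F$-signature of its local ring at the vertex \cite{Tucker}. We use the following two results.

\begin{itemize}
\item[(i)] $X$ is globally $F$-regular if and only if $R(X,H)$ is strongly $F$-regular \cite[Proposition~5.3]{SS}, if and only if $s(X,H)>0$ \cite{AL}. In this case $X$ is $F$-split.
\item[(ii)] (Carvajal-Rojas \cite{CR}.) Let $(R,\mathfrak m)\subset(R_1,\mathfrak m_1)$ be a finite extension of $F$-finite normal local domains with the same residue field, of generic degree $d$. Assume that a surjective map $\tau\in\Hom_R(R_1,R)$ freely generates $\Hom_R(R_1,R)$ over $R_1$, and that $\tau(\mathfrak m_1)\subset\mathfrak m$. Then the $F$-signatures satisfy $s(R_1)=d\cdot s(R)$.
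\end{itemize}

\begin{thm}\label{thm:cover}
Let $X$ be globally $F$-regular. Then there is a finite purely inseparable morphism $\pi:Y\to X$ from a normal variety, of degree at most $1/s(X,H)$, such that:
\begin{enumerate}
\item $Y$ is globally $F$-regular and $K_Y\sim\pi^*K_X$.
\item $\mumin(T_Y)>0$ with respect to $\pi^*H$.
\item For $m\geq1$, the sheaf $((\Omega^1_Y)^{\otimes m})^{\vee\vee}$ has no pseudo-effective subsheaf of rank one. In particular, $H^0(Y,\Omega_Y^{[i]})=0$ for $i>0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, $\mumin(T_X)\geq0$. If the inequality is strict, we take $Y=X$. Assume that $\mumin(T_X)=0$. Let $\sG\subsetneq T_X$ be the step of the Harder--Narasimhan filtration formed by the factors of positive slope. Then $\deg(T_X/\sG)=0$, and $\sG$ is a foliation by Lemma~\ref{lem:HNfol} with $B=0$. We use the notation of \S\ref{sec:fol}. By \eqref{eq:canonical}, the divisor of $\rho^*\sigma$ is effective of degree zero. Hence the section $\sigma$ of \eqref{eq:sigma} generates $\omega_{Z/U'}$.

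Let $\pi_1:X_1\to X$ be the normalization of $X$ in $k(Z)^{1/p}$. It is purely inseparable of degree $d=p^{n-\rk\sG}\geq p$, and $(\pi_{1*}\sO_{X_1})|_U=\sA^{1/p}$. We define an $\sO_X$-linear map
\[
\tau:\pi_{1*}\sO_{X_1}\to\sO_X,\qquad\tau(a^{1/p}):=\phi(a).
\]
The $p$-th power map identifies $\tau|_U$ with $\sigma$. Hence $\tau$ freely generates $\sHom(\pi_{1*}\sO_{X_1},\sO_X)$ over $\pi_{1*}\sO_{X_1}$ on $U$, and so on $X$ by reflexivity. In particular, $K_{X_1}\sim\pi_1^*K_X$.

Set $R:=R(X,H)$ and $R_1:=R(X_1,\pi_1^*H)$. Then $R\subset R_1$ is a finite extension of normal graded domains, of generic degree $d$. The map $\tau$ induces an $R$-linear map $R_1\to R$ which preserves degrees and sends $1$ to $1$. It is therefore surjective, and it respects the irrelevant ideals. The induced map $R_1\to\Hom_R(R_1,R)$ of reflexive $R$-modules is an isomorphism away from the vertex, which has codimension $n+1\geq2$. Hence it is an isomorphism. Now (ii) gives
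\[
s(X_1,\pi_1^*H)=d\cdot s(X,H),
\]
and $X_1$ is globally $F$-regular by (i).

We repeat the construction with $(X_1,\pi_1^*H)$. Since an $F$-signature is at most $1$, the process stops, at a cover $Y$ of degree at most $1/s(X,H)$. This $Y$ satisfies (a) and (b). By Corollary~\ref{cor:tensor} applied to $Y$, every nonzero subsheaf of $(\Omega^{[1]}_Y)^{\otimes m}$ has negative degree, which gives (c).
\end{proof}

\begin{ex}\label{ex:toric}
The cover cannot be omitted. Let $p\geq3$, and let $X=\PP^2/\mu_p$ be the toric surface given by the fan of $\PP^2$ in the lattice $\ZZ^2+\ZZ\cdot\frac1p(1,2)$. It is globally $F$-regular, being toric. The vectors $(1,0)$, $(0,1)$, $(-1,-1)$ remain primitive, and the character lattice is
\[
M=\{(m_1,m_2)\in\ZZ^2\mid m_1+2m_2\equiv0 \bmod p\}.
\]
For $m=(p,0)$, we have $m\in M\setminus pM$, and the divisor of the character $\chi^m$ is divisible by $p$. Hence $d\chi^m/\chi^m$ is a nonzero section of $\Omega_X^{[1]}$. Here one can take $Y=\PP^2$.
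\end{ex}

\begin{rem}
If $s(X,H)>1/p$, then $Y=X$. We do not know whether one can take $Y=X$ for every smooth globally $F$-regular $X$.
\end{rem}

\end{document}
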